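\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nil}{\operatorname{nil}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\St}{\mathcal{A}_\ast}

\begin{document}
\title[Effective homotopy nilpotency]{Effective homotopy nilpotency in localized Lie groups and gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper has three aims.
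The first is to bound the homotopy nilpotency class of a $p$-localized compact connected Lie group at every prime where it is finite. The bound is quasi-polynomial in the dimension.
The second is to extend this bound to gauge groups.
The third, on which the others depend, is to make the nilpotence theorem of Devinatz, Hopkins and Smith effective: if a map from a $d$-dimensional finite spectrum to the sphere vanishes in $\MU$, then its $s$-th smash power is null for some $s\le\exp(O((\log d)^2))$.
The method also shows that, for odd $p$, the $p$-torsion of the $d$-th stable stem is annihilated by $p^e$ with $e=O(d^{\log2/\log p}\log d)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a compact connected Lie group and $p$ a prime.
The larger $p$ is, the closer the localization $G_{(p)}$ comes to being commutative.
McGibbon \cite{McG} found the primes at which $G_{(p)}$ is homotopy commutative.
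Saumell \cite{Sau} and Hasui--Kishimoto--Tsutaya \cite{HKT} measured the improvement beyond that point: if $G$ has type $\{n_1,\ldots,n_\ell\}$ and $p>kn_\ell$, then $G_{(p)}$ is a $C_k$-space in the senses of Williams and of Sugawara.
Small primes lie outside this picture. For simple $G$ and $p<2n_\ell$, even homotopy commutativity fails, apart from $\Sp(2)$ at $3$ and $\mathrm{G}_2$ at $5$.

At such primes, the distance from commutativity is measured by the following invariant \cite{BG}.
Let $c\colon G\wedge G\to G$ be the commutator, and define $c_i\colon G^{\wedge i}\to G$ by $c_1=1$ and $c_{i+1}=c\circ(1\wedge c_i)$.
The \textit{homotopy nilpotency class} $\nil G$ is the least $i$ for which $c_{i+1}$ is null-homotopic.
Its finiteness was settled in \cite{Hop,Rao}.

\begin{thm}[Hopkins and Rao]
The class $\nil G_{(p)}$ is finite if and only if $H_\ast(G;\mathbb{Z})$ has no $p$-torsion.
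\end{thm}

Hopkins' proof uses the nilpotence theorem \cite{DHS} and provides no bound.
Bounds are known when $G_{(p)}$ splits into factors of very small rank.
Kaji and Kishimoto \cite{KK} showed that the class is at most $3$ at regular primes, and quasi-regular primes were treated by Kishimoto \cite{Kis} for $\SU(n)$ and by Theriault \cite{The} for exceptional groups.
For a fixed $p$, these results cover only finitely many simple groups.
To our knowledge, no explicit upper bound was available for $\nil\SU(n)_{(p)}$ with $p$ fixed and $n$ arbitrary.

Our first aim is to give a bound in every case where one can exist.
For an integer $d\ge2$, put
\[
\nu_p(d)=\bigl(6(h+1)^2d\bigr)^h,\qquad\text{where }h=\lfloor\log_pd\rfloor.
\]

\begin{thm}\label{thmA}
Let $G$ be a compact connected Lie group of dimension $\delta\ge1$.
If $H_\ast(G;\mathbb{Z})$ has no $p$-torsion, then
\[
\nil G_{(p)}\le6\delta\,\nu_p(2\delta).
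\]
If $H_\ast(G;\mathbb{Z})$ is torsion free, then $\nil G\le6\delta\,\nu_2(2\delta)$.
\end{thm}

Thus $\nil\SU(n)$ and $\nil\Sp(n)$ are at most $\exp(O((\log n)^2))$.
The bound improves as $p$ grows: in the range $2\delta<p^{h+1}$, it is at most a constant depending only on $h$ times $\delta^{h+1}$.

Our second aim concerns the gauge group $\mathcal{G}(P)$ of a principal $G$-bundle $P$.
Following \cite{HKT}, we write $\mathcal{G}(P)_{(p)}$ for the loop space of $B\mathcal{G}(P)_{(p)}$.

\begin{thm}\label{thmB}
Let $G$ be a compact connected Lie group of dimension $\delta\ge1$ with no $p$-torsion in homology.
For every principal $G$-bundle $P$ over a connected finite complex $B$,
\[
\nil\mathcal{G}(P)_{(p)}\le6(\cat B+1)\,\delta\,\nu_p(2\delta).
\]
\end{thm}

Both theorems come from our third aim, which is an effective form of the nilpotence theorem.
We say that a map $f\colon F\to\Sph$ to the sphere spectrum is \textit{null in} a ring spectrum $R$ if its composite with the unit of $R$ is null-homotopic.
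A finite spectrum has \textit{dimension at most $d$} if it can be built from cells of dimension at most $d$.

\begin{thm}\label{thmC}
Localize at $p$.
Let $F$ be a finite spectrum of dimension at most $d$, where $d\ge2$.
If $f\colon F\to\Sph$ is null in $\MU$, then $f^{\wedge\nu_p(d)}$ is null-homotopic.
\end{thm}

\begin{cor}\label{corC}
Let $R$ be a connective $p$-local homotopy associative ring spectrum and $d\ge2$.
If $\alpha\in\pi_dR$ maps to zero in $\MU_dR$, then $\alpha^{\nu_p(d)}=0$.
In particular, this holds for every $\alpha\in\pi_d\Sph_{(p)}$.
\end{cor}

That some power vanishes is the theorem of Devinatz--Hopkins--Smith \cite{DHS}, and for the sphere it is due to Nishida \cite{Nis}.
Nishida's argument is effective, but the exponent it gives for an element of order $p^r$ grows exponentially with $r$; see \cite[Chapter II]{BMMS}.

The method also bounds such orders.
Classical vanishing lines, as refined by Gonz\'alez \cite{Gon}, show that $\pi_d\Sph_{(p)}$ is annihilated by $p^e$ with $e$ linear in $d$.
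Burklund \cite{Bur} improved this to $e=o(d)$ by means of the nilpotence theorem.
At odd primes, we obtain a power saving.

\begin{thm}\label{thmD}
Let $p$ be odd, $d\ge2$ and $h=\lfloor\log_pd\rfloor$.
Then $\pi_d\Sph_{(p)}$ is annihilated by $p^e$, where
\[
e=(3h+2)2^h\le(3h+2)\,d^{\log2/\log p}.
\]
\end{thm}

We do not claim that these bounds are sharp. In particular, we do not know whether $\nu_p(d)$ can be replaced by a polynomial in $d$.

The proof of Theorem \ref{thmC} does not assume the nilpotence theorem, but it takes its outline from \cite{DHS}.
We descend from $\MU$ to $\Sph$ through Ravenel's spectra $X(n)$, using the action of $\Omega^2S^{2n+1}$ on $X(n)$ and the relation of this space to the Eilenberg--Mac Lane spectrum found by Mahowald \cite{Mah} and R.~Cohen \cite{Coh}.
In \cite{DHS}, the passage from $X(n+1)$ to $X(n)$ goes through a sequence of intermediate spectra.
The new ingredient here is to do it in a single step, by taking local cohomology of the weight-graded ring $\Sigma^\infty_+\Omega^2S^{2n+1}$.
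The cost of this step depends only logarithmically on the dimension reached in the earlier steps (Proposition \ref{prp_key}).
Localizations of graded $E_2$-algebras are used in a related way, for homological stability, by Randal-Williams \cite{RW}.
The reduction of Theorem \ref{thmA} to a stable statement follows the idea of Hopkins \cite{Hop}.

The paper proceeds as follows.
Section \ref{sec_Thom} recalls the spectra $X(n)$ and the homology of $\Omega^2S^{2n+1}$.
Section \ref{sec_local} constructs the local cohomology modules, and Section \ref{sec_reduction} uses them to pass from $X(n+1)$ to $X(n)$.
Theorems \ref{thmC} and \ref{thmD} are proved in Section \ref{sec_stable}, Theorem \ref{thmA} in Section \ref{sec_Lie}, and Theorem \ref{thmB} in Section \ref{sec_gauge}.

\section{Thom spectra and double loop spaces}\label{sec_Thom}

In this section, we collect the known facts on which the argument is built.
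Until the end of Section \ref{sec_stable}, all spectra are localized at $p$.
We write $H$ for the mod $p$ Eilenberg--Mac Lane spectrum and $H_\ast$ for mod $p$ homology.
A spectrum is \textit{$b$-connective} if its homotopy groups vanish below degree $b$.

\subsection{The graded algebra $A$}

We use $\mathbb{Z}$-graded spectra $M=\{M_u\}$, and call $u$ the \textit{weight}.
The $m$-sphere placed in weight $u$ is denoted by $S^m(u)$, and an ordinary spectrum is regarded as having weight $0$.

Fix $n\ge1$, and let $A$ be the free $E_2$-algebra on $S^{2n-1}(1)$.
Each $A_u$ is a finite spectrum, and $A_0=\Sph$.
By the Snaith splitting, the underlying augmented $E_2$-algebra of $A$ is $\Sigma^\infty_+\Omega^2S^{2n+1}$.
Since $A$ is an $E_2$-algebra, left $A$-modules form a monoidal category under $\otimes_A$, and extension of scalars along an $E_2$-map is a monoidal functor \cite{HA}.
An \textit{$A$-cell} of weight $u$ and dimension $m$ is the module $A\wedge S^m(u)$.

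\begin{lem}\label{lem_cells}
The graded $A$-module $\Sph$ is the colimit of a sequence
\[
A=T_0\to T_1\to T_2\to\cdots
\]
with $T_w/T_{w-1}\simeq A\wedge S^{2nw}(w)$.
\end{lem}

\begin{proof}
If a graded $A$-module $M$ is concentrated in weights $\ge w$, then the cofiber of $A\wedge M_w(w)\to M$ is concentrated in weights $>w$.
Iterating this gives a filtration of $M$ whose subquotients are the free modules on the weight components of $\Sph\otimes_AM$.
For $M=\Sph$, the bar construction $\Sph\otimes_A\Sph$ is the free $E_1$-algebra on $S^{2n}(1)$ \cite[Section 5.2.2]{HA}. This is $\bigvee_{w\ge0}S^{2nw}(w)$.
\end{proof}

\subsection{The spectra $X(n)$}

Let $X(n)$ be the Thom spectrum of the double loop map $\Omega\SU(n)\to\Omega\SU\simeq BU$; see \cite[Chapter 9]{Rav}.
It is a connective $E_2$-ring with $H_\ast(X(n);\mathbb{Z}_{(p)})=\mathbb{Z}_{(p)}[b_1,\ldots,b_{n-1}]$, where $|b_i|=2i$.
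We have $X(1)=\Sph$ and $X(\infty)=\MU$.

The fiber sequence of double loop maps
\[
\Omega^2S^{2n+1}\to\Omega\SU(n)\to\Omega\SU(n+1)
\]
exhibits $\Omega\SU(n+1)$ as the homotopy orbit space of $\Omega^2S^{2n+1}$ acting on $\Omega\SU(n)$, as spaces over $BU$.
The Thom spectrum functor is symmetric monoidal and preserves colimits.
We therefore obtain a map of ungraded $E_2$-rings $A\to X(n)$ and an equivalence under $X(n)$
\begin{equation}\label{eq_Thom}
X(n+1)\simeq X(n)\otimes_A\Sph;
\end{equation}
compare \cite{Bea}.

\begin{lem}\label{lem_trivial}
Let $f\colon F\to\Sph$ be a map from a finite spectrum.
\begin{enumerate}
\item If $F$ has dimension at most $d$, where $d\ge2$, and $f$ is null in $\MU$, then $f$ is null in $X(d)$.
\item If $n+1$ is not a power of $p$ and $f$ is null in $X(n+1)$, then $f$ is null in $X(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
The fiber of $X(d)\to\MU$ is $(2d-1)$-connective and $d<2d-1$. This proves (1).

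For (2), let $\chi\in\pi_{2n-1}X(n)$ be the image of the generator of $A$.
By Lemma \ref{lem_cells} and \eqref{eq_Thom}, the group $\pi_{2n}(X(n+1)/X(n))$ is $\mathbb{Z}_{(p)}$, and the boundary map takes a generator to $\pm\chi$.
The map from $\pi_{2n}X(n+1)=\pi_{2n}\MU$ to this group records the coefficient of $b_n$ in the Hurewicz image.
By Milnor's computation of $\pi_\ast\MU$, it is surjective when $n+1$ is not a power of $p$.
Hence $\chi=0$.
Since $A$ is free, the $E_2$-map $A\to X(n)$ factors through the augmentation.
Then $X(n+1)\simeq X(n)\wedge(\Sph\otimes_A\Sph)$ retracts onto $X(n)$.
\end{proof}

\subsection{The homology of $A$}

Put $Q=H_\ast(A)$. By \cite[Chapter III]{CLM},
\[
Q=\begin{cases}
\Lambda(x_0,x_1,\ldots)\otimes\Fp[y_1,y_2,\ldots]&\text{for $p$ odd},\\
\mathbb{F}_2[x_0,x_1,\ldots]&\text{for $p=2$},
\end{cases}
\]
where we put $y_j=x_{j-1}^2$ for $p=2$.
The classes $x_j$ and $y_j$ have weight $p^j$, and dimensions $2np^j-1$ and $2np^j-2$ respectively.
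At every prime, $Q$ is a free $\Fp[y_1,y_2,\ldots]$-module on the square-free monomials in the $x_j$.

Let $\St$ be the dual Steenrod algebra, and let $\xi_i,\tau_i$ denote the \textit{conjugates} of Milnor's generators, so that $\xi_0=1$ and
\[
\Delta\xi_i=\sum_{a=0}^i\xi_a\otimes\xi_{i-a}^{p^a},\qquad
\Delta\tau_i=1\otimes\tau_i+\sum_{a=0}^i\tau_a\otimes\xi_{i-a}^{p^a}.
\]
For $p=2$, we obtain the same formulas by putting $\xi_i=\zeta_i^2$ and $\tau_i=\zeta_{i+1}$, where the $\zeta_i$ are the conjugate generators.
With a suitable choice of signs of the generators, the coaction on $Q$ is given by the well-known formulas
\begin{equation}\label{eq_coaction}
\psi(y_j)=\sum_{a=0}^{j-1}\xi_a\otimes y_{j-a}^{p^a},\qquad
\psi(x_j)=1\otimes x_j+\sum_{a=0}^{j-1}\tau_a\otimes y_{j-a}^{p^a},
\end{equation}
which follow from the Nishida relations.
In particular, the ideal $I_j=(y_1,\ldots,y_j)$ is \textit{invariant}: $\psi(I_j)$ and $1\otimes I_j$ generate the same ideal of $\St\otimes Q$.
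We put $I_0=0$, and call a $Q$-module \textit{$I_j$-torsion} if each element is annihilated by a power of $I_j$.

The next lemma is a form of the algebra behind the results of \cite{Mah,Coh}.

\begin{lem}\label{lem_cofree}
Let $j\ge1$, and let $C$ be a $Q$-module in the category of weight-graded $\St$-comodules.
If $C$ is $I_{j-1}$-torsion and $y_j$ acts bijectively on $C$, then $\Ext^{\sigma}_{\St}(\Fp,C)=0$ for all $\sigma>0$.
\end{lem}

\begin{proof}
The annihilators in $C$ of the powers of $I_{j-1}$ are subcomodules, and they exhaust $C$.
The successive quotients are modules over the comodule algebra $Q'=y_j^{-1}Q/I_{j-1}$, in which $y_j$ is primitive.
Since $\Ext_{\St}(\Fp,-)$ commutes with filtered colimits, we may assume that $C$ is a $Q'$-module.

Define an algebra map $\varphi\colon\St\to Q'$ by
\[
\varphi(\xi_i)=y_{j+i}\,y_j^{-p^i},\qquad\varphi(\tau_i)=x_{j+i}\,y_j^{-p^i}.
\]
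It preserves dimensions and takes values in weight $0$. For $p=2$, it respects the relations $\tau_i^2=\xi_{i+1}$.
Reducing \eqref{eq_coaction} modulo $I_{j-1}$ shows that $\varphi$ is a map of comodules.
So each weight component of $C$ is a Hopf module over $\St$.
By the fundamental theorem of Hopf modules, it is an extended comodule.
\end{proof}

\section{Local cohomology}\label{sec_local}

In this section, we construct $A$-modules with two properties: they are highly connected, and maps of large Adams filtration lift to them.
Let $\widehat{A}$ be the weightwise $p$-completion of $A$.
We say that a map $z\colon Z\to\Sph$ is a \textit{$k$-fold ghost} if it is a composite
\[
Z=Z_k\to Z_{k-1}\to\cdots\to Z_0=\Sph
\]
of maps between finite spectra, each of which induces zero on $H_\ast$.

\begin{prp}\label{prp_local}
For each $k\ge1$, there is a map of graded $A$-modules $\Gamma_k\to\widehat{A}$ with the following properties.
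\begin{enumerate}
\item The spectrum $(\Gamma_k)_u$ is $(2nu-1)$-connective for $u\le p^k$.
\item If $z\colon Z\to\Sph$ is a $k$-fold ghost, then the composite $Z\to\Sph\to\widehat{A}_0$ lifts to $(\Gamma_k)_0$.
\end{enumerate}
\end{prp}

\begin{proof}
\textit{Construction.}
Consider the cosimplicial graded $E_2$-ring
\[
B^q=H^{\wedge(q+1)}\wedge A.
\]
Its totalization is $\widehat{A}$, and $\pi_\ast B^q=\St^{\otimes q}\otimes Q$.
Each of the $q+1$ structure maps $B^0\to B^q$ is flat on homotopy groups.
By invariance, the images of $I_j$ under these maps all generate the same ideal, which we also call $I_j$.

Let $\Gamma^q_j\to B^q$ be the universal map from a $B^q$-module with $I_j$-torsion homotopy groups; see \cite{GM} and \cite[Section 7.1]{SAG}.
It can be constructed inductively by $\Gamma^q_0=B^q$ and the fiber sequences
\[
\Gamma^q_j\to\Gamma^q_{j-1}\to\Gamma^q_{j-1}[y_j^{-1}],
\]
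and it is preserved by extension of scalars.
The universal property shows that it depends only on the ideal $I_j$.
It follows that the $\Gamma^q_j$ form a cosimplicial $B^\bullet$-module $\Gamma^\bullet_j$ whose structure maps become equivalences after extension of scalars.
The same holds for the cofiber $L^\bullet_j$ of $\Gamma^\bullet_j\to\Gamma^\bullet_{j-1}$.

Since $y_1,y_2,\ldots$ is a regular sequence in $Q$, we have
\begin{align*}
\pi_\ast\Gamma^0_j&=\Sigma^{-j}\,Q/(y_1^\infty,\ldots,y_j^\infty),\\
\pi_\ast L^0_j&=\Sigma^{1-j}\,y_j^{-1}Q/(y_1^\infty,\ldots,y_{j-1}^\infty).
\end{align*}
By flatness, these are $Q$-modules in $\St$-comodules, and $\pi_\ast\Gamma^\bullet_j$ and $\pi_\ast L^\bullet_j$ are their cobar complexes.
Put $\Gamma_j=\Tot\Gamma^\bullet_j$ and $L_j=\Tot L^\bullet_j$.
Then $\Gamma_0=\widehat{A}$, and we have fiber sequences of graded $A$-modules
\[
\Gamma_j\to\Gamma_{j-1}\to L_j.
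\]

\textit{Proof of (1).}
The module $\pi_\ast\Gamma^0_k$ has a basis of monomials, with dimensions lowered by $k$.
In these monomials, each $x_j$ has exponent $0$ or $1$, the exponents of $y_1,\ldots,y_k$ are negative, and the exponents of the other $y_j$ are non-negative.

For a class of weight $u$ and dimension $m$, put
\[
\lambda=m-2nu+\frac{2u}{p^{k+1}}.
\]
This quantity is additive under products, and
\[
\lambda(x_j)=-1+2p^{j-k-1},\qquad\lambda(y_j)=-2+2p^{j-k-1}.
\]
Both values are non-negative for $j>k$ and non-positive for $j\le k$.
So the minimum of $\lambda$ on our basis is attained at
\[
\Sigma^{-k}\,\frac{x_0x_1\cdots x_k}{y_1\cdots y_k},
\]
which has weight $1$ and dimension $2n-1$.
Every non-zero class of weight $u\le p^k$ and dimension $m$ therefore satisfies
\[
m-2nu\ge-1-\frac{2(u-1)}{p^{k+1}}>-2.
\]
Thus $(\Gamma^0_k)_u$ is $b$-connective, where $b=2nu-1$.

The normalized cobar complex in cosimplicial degree $q$ is obtained by tensoring with $q$ copies of the positive-degree part of $\St$.
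Hence every layer of the Tot tower of $(\Gamma^\bullet_k)_u$ is $b$-connective.
The maps in the tower are then surjective on $\pi_b$, and so its limit is $b$-connective.

\textit{Proof of (2).}
Let $W$ be a finite spectrum with Spanier--Whitehead dual $DW$.
Lemma \ref{lem_cofree} applies to $\pi_\ast L^0_j\otimes H_\ast(DW)$.
So the Bousfield--Kan spectral sequence for maps from $W$ to $(L_j)_0$ is concentrated in filtration $0$ at the $E_2$-term.
It therefore converges completely, and
\[
[W,(L_j)_0]\to[W,(L^0_j)_0]
\]
is injective.
Since $(L^0_j)_0$ is an $H$-module, it follows that a map of finite spectra which is zero on $H_\ast$ induces zero on $[-,(L_j)_0]$.

Now suppose that $Z_{j-1}\to\Sph\to\widehat{A}_0$ has been lifted to $(\Gamma_{j-1})_0$.
Then the composite
\[
Z_j\to Z_{j-1}\to(\Gamma_{j-1})_0\to(L_j)_0
\]
is null, so $Z_j\to\widehat{A}_0$ lifts to $(\Gamma_j)_0$.
Induction on $j$ completes the proof.
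\end{proof}

\section{Reduction of the Thom spectrum}\label{sec_reduction}

In this section, we prove the estimate from which all our theorems follow.
Its essential feature is that the exponent $N$ does not depend on the dimension $D$.

\begin{prp}\label{prp_key}
Let $D\ge1$, $E\ge0$ and $N=E+2$, and let $k$ satisfy $ND\le p^k$.
Suppose that
\begin{enumerate}
\item $g\colon F\to\Sph$ is null in $X(n+1)$, where $F$ is finite of dimension at most $D$;
\item $z\colon Z\to\Sph$ is a $k$-fold ghost, where $Z$ has dimension at most $E$.
\end{enumerate}
Then $g^{\wedge N}\wedge z$ is null in $X(n)$.
\end{prp}

\begin{proof}
Let $\iota\colon J\to A$ be the fiber of the map $A\to T_D$ of Lemma \ref{lem_cells}.
The module $J$ is built from one $A$-cell of weight $w$ and dimension $2nw-1$ for each $1\le w\le D$.
Put
\[
M=J^{\otimes_AN}\wedge Z,\qquad\mu=\iota^{\otimes N}\wedge z\colon M\to A.
\]
We first show that $\mu$ is null as a map of graded $A$-modules.

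The module $M$ is built from finitely many $A$-cells.
A cell of weight $u$ has $u\le ND\le p^k$, and its dimension is at most
\[
2nu-N+E=2nu-2.
\]
By Proposition \ref{prp_local} (1), every map of graded $A$-modules $M\to\Gamma_k$ is therefore null.
On the other hand, $\mu$ factors through $1\wedge z\colon A\wedge Z\to A$.
Since $A\wedge Z$ is a free module, Proposition \ref{prp_local} (2) shows that the $A$-module map $A\wedge Z\to A\to\widehat{A}$ factors through $\Gamma_k$.
Hence $\mu$ becomes null in $\widehat{A}$.

The spectrum of graded $A$-module maps from $M$ to $A$ is finite, because each $A_u$ is finite.
Its $p$-completion is the spectrum of such maps from $M$ to $\widehat{A}$.
The homotopy groups of a finite $p$-local spectrum inject into those of its completion, so $\mu$ is null.

Now forget the weights, and put $R=X(n)$.
By \eqref{eq_Thom} and Lemma \ref{lem_cells}, the fiber of $R\otimes_AT_D\to X(n+1)$ is $(2n(D+1)-1)$-connective.
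Since $D<2n(D+1)-1$, assumption (1) implies that the composite $F\to R\to R\otimes_AT_D$ is null.
So the $R$-module map $R\wedge g$ factors as
\[
R\wedge F\to R\otimes_AJ\xrightarrow{R\otimes_A\iota}R.
\]
Extension of scalars is monoidal. Taking $N$-th tensor powers over $R$ and smashing with $z$, we see that $R\wedge g^{\wedge N}\wedge z$ factors through $R\otimes_A\mu$, which is null.
\end{proof}

\section{Proof of Theorems \ref{thmC} and \ref{thmD}}\label{sec_stable}

In this section, we apply Proposition \ref{prp_key} with two different choices of $z$.
Throughout, $d\ge2$ and $h=\lfloor\log_pd\rfloor$.
In descending from $X(d)$ to $X(1)=\Sph$, Lemma \ref{lem_trivial} leaves only the $h$ steps from $X(n+1)$ to $X(n)$ with $n+1=p^h,p^{h-1},\ldots,p$.

\begin{proof}[Proof of Theorem \ref{thmC}]
Put $k=3(h+1)^2$ and $N=kd+2$, so that $N+k\le2kd$.
Since $f$ is null in $\MU$, it is zero on $H_\ast$.
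Hence $z=f^{\wedge k}$ is a $k$-fold ghost, and its source has dimension at most $E=kd$.

We claim that after $i$ of the $h$ steps, $f^{\wedge s}$ is null in the Thom spectrum we have reached, for some $s\le(2kd)^i$.
For $i=0$, this is Lemma \ref{lem_trivial} (1).
Assume the claim for some $i<h$, and put $g=f^{\wedge s}$ and $D=sd$.
We have $d<p^{h+1}$ and $2k=6(h+1)^2\le2^{2h+3}$. Therefore
\[
ND\le(2kd)^hd<2^{h(2h+3)}\,p^{(h+1)^2}\le p^k.
\]
Proposition \ref{prp_key} shows that $g^{\wedge N}\wedge z=f^{\wedge(sN+k)}$ is null in the next Thom spectrum.
Since $sN+k\le2kd\cdot s$, the claim follows for $i+1$.

For $i=h$, we find that $f^{\wedge s}$ is null-homotopic for some $s\le(2kd)^h=\nu_p(d)$.
\end{proof}

Let $\overline{\MU}$ be the fiber of $\Sph\to\MU$. It is a $1$-connective spectrum of finite type.
Let $K$ be a finite $d$-skeleton of $\overline{\MU}$.
The canonical map $f_K\colon K\to\Sph$ is null in $\MU$.

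\begin{proof}[Proof of Corollary \ref{corC}]
The element $\alpha$ lifts to $\pi_d(\overline{\MU}\wedge R)$.
Since $R$ is connective, it lifts further to $\pi_d(K\wedge R)$.
So $\alpha^s$ factors through $f_K^{\wedge s}\wedge R$, and Theorem \ref{thmC} applies.
For $R=\Sph$, the hypothesis always holds, because $\pi_d\Sph$ is finite and $\pi_d\MU$ is torsion free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Put $k=2h+1$.
The map $z=p^k\colon\Sph\to\Sph$ is a $k$-fold ghost, for which we can take $E=0$ and $N=2$.
Define
\[
g_i=p^{(2^i-1)k}f_K^{\wedge2^i},
\]
so that $g_{i+1}=g_i^{\wedge2}\wedge z$.
The source of $g_i$ has dimension at most $D=2^id$, and $2D\le2^hd<p^k$ for $i<h$.
Applying Proposition \ref{prp_key} at each of the $h$ steps, we find that $g_h$ is null-homotopic.

An element of $\pi_d\Sph$ of Adams--Novikov filtration at least $2^h$ lifts to $\overline{\MU}^{\wedge2^h}$, and hence to $K^{\wedge2^h}$ by cellular approximation.
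It is therefore annihilated by $p^{2^h(2h+1)}$.

It remains to treat the filtration quotients in filtration $\sigma<2^h$.
Each is a subquotient of $\Ext^{\sigma,d+\sigma}_{\MU_\ast\MU}(\MU_\ast,\MU_\ast)$, which vanishes unless $d+\sigma=2t$ is even.
We use a standard bound for this group; compare \cite{Bur}.
For $q$ prime to $p$, the Adams operation $\psi^q$ is a ring self-map of $\MU$.
It acts on the cobar complex in internal degree $2t$ as multiplication by $q^t$, and it induces the identity on $\Ext$.
So $q^t-1$ annihilates the group.
Choose $q$ to be a primitive root modulo $p^2$.
Since $0<t\le d<p^{h+1}$, the $p$-adic valuation of $q^t-1$ is at most $h+1$.

Altogether, $\pi_d\Sph$ is annihilated by $p^e$ with $e=2^h(2h+1)+2^h(h+1)$.
\end{proof}

\section{Homotopy nilpotency of Lie groups}\label{sec_Lie}

In this section, we prove Theorem \ref{thmA}.
Let $G$ be a compact connected Lie group of dimension $\delta\ge1$ with no $p$-torsion in homology, and put $r=\nu_p(2\delta)$.
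We give $G$, up to homotopy, a cell structure with a single $0$-cell and no cells above dimension $\delta$.
All spaces and spectra are localized at $p$ until the last paragraph.

\begin{lem}\label{lem_stable}
The map $c_{r+1}\colon G^{\wedge(r+1)}\to G$ is stably null-homotopic.
\end{lem}

\begin{proof}
Put $Y=\Sigma^\infty G$.
The Pontryagin algebra $H_\ast(G;\mathbb{Q})$ is graded commutative, so $c$ is zero on reduced rational homology.
Since $G$ has no $p$-torsion, $\MU_\ast Y$ and $\MU_\ast(Y\wedge Y)$ are free $\MU_\ast$-modules.
The first is torsion free, so $c$ is zero on $\MU$-homology.
The second is free, so the composite $Y\wedge Y\to Y\to\MU\wedge Y$ is null.
Equivalently, the adjoint
\[
f\colon Y\wedge Y\wedge DY\to\Sph
\]
of $c$ is null in $\MU$.
Its source has dimension at most $2\delta$, and so $f^{\wedge r}$ is null by Theorem \ref{thmC}.

Let $\hat{c}\colon Y\to\End(Y)=Y\wedge DY$ be the other adjoint of $c$.
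Then $\hat{c}^{\wedge r}$ is adjoint to $f^{\wedge r}$, and hence is null.
The map $c_{r+1}$ is stably adjoint to
\[
Y^{\wedge r}\xrightarrow{\hat{c}^{\wedge r}}\End(Y)^{\wedge r}\xrightarrow{\text{composition}}\End(Y),
\]
which proves the lemma.
\end{proof}

To return to spaces, put $m=2(r+1)\delta$ and $W=G^{\wedge m}$.
The cells of $W$ other than the basepoint lie in dimensions between $m$ and $m\delta$.
Let $W_i$ be the skeleton of $W$ of dimension $m+im/2-1$.
Then $W_0=\ast$ and $W_{2\delta}=W$.

\begin{lem}\label{lem_unstable}
For $0\le i\le2\delta$, the restriction of
\[
1\wedge c_{ir+1}\colon W\wedge G^{\wedge(ir+1)}\to W\wedge G
\]
to $W_i\wedge G^{\wedge(ir+1)}$ is null-homotopic.
\end{lem}

\begin{proof}
We argue by induction on $i$, the case $i=0$ being trivial.
The cells of $V=W_i/W_{i-1}$ lie in dimensions between $a$ and $a+m/2-1$, for some $a\ge m$.
So $V\wedge G$ is $a$-connected, while
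\[
\dim(V\wedge G^{\wedge(r+1)})\le a+m-1<2a.
\]
By Lemma \ref{lem_stable} and the Freudenthal suspension theorem, the map $1_V\wedge c_{r+1}$ is null-homotopic.

Put $j=(i-1)r+1$.
By the induction hypothesis, the restriction of $1\wedge c_j$ to $W_i\wedge G^{\wedge j}$ factors through $V\wedge G^{\wedge j}$ up to homotopy.
We also have $c_{ir+1}=c_j\circ(1\wedge c_{r+1})$, where $c_{r+1}$ is applied to the last $r+1$ variables.
Hence the restriction in question factors through
\[
1\wedge1\wedge c_{r+1}\colon V\wedge G^{\wedge(j-1)}\wedge G^{\wedge(r+1)}\to V\wedge G^{\wedge(j-1)}\wedge G,
\]
which is null-homotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We have $c_{m+2\delta r+1}=c_{m+1}\circ(1_W\wedge c_{2\delta r+1})$, and this is null-homotopic by Lemma \ref{lem_unstable}.
Therefore
\[
\nil G_{(p)}\le m+2\delta r=4\delta r+2\delta\le6\delta r.
\]
For the integral statement, note that $\nu_p(2\delta)\le\nu_2(2\delta)$ for every $p$.
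A map from a finite complex to $G$ is null-homotopic if it is so after localization at each prime \cite{HMR}, and the result follows.
\end{proof}

\begin{rem}
The proof applies without change to any connected topological group which has the homotopy type of a finite complex of dimension $\delta$ and has no $p$-torsion in homology.
\end{rem}

\section{Gauge groups}\label{sec_gauge}

In this section, we deduce Theorem \ref{thmB} by a covering argument of a standard kind.
For earlier work on the homotopy nilpotency of gauge groups, see Crabb--Sutherland--Zhang \cite{CSZ}.

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose a topological group $G'$, with the structure of a CW complex, such that $BG'\simeq BG_{(p)}$.
Let $P'$ be the principal $G'$-bundle over $B$ induced from $P$.
As a loop space, $\mathcal{G}(P)_{(p)}$ is weakly equivalent to the group of sections of the adjoint bundle $\ad P'$; see \cite[Section 5]{HKT}.

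Put $v=6\delta\,\nu_p(2\delta)$ and $b=\cat B$.
Cover $B$ by open sets $U_0,\ldots,U_b$ over which $P'$ is trivial, and choose closed sets $C_i\subset U_i$ which still cover $B$.
Let
\[
\kappa\colon(\ad P')^{\wedge(v+1)}\to\ad P'
\]
be the fiberwise iterated commutator, where the smash product is taken over $B$.
By Theorem \ref{thmA}, $\kappa$ is fiberwise pointed null-homotopic over each $U_i$.
Run this null-homotopy for a time given by a function $B\to[0,1]$ which is supported in $U_i$ and equal to $1$ on $C_i$.
This deforms $\kappa$, through fiberwise pointed maps, to a map $\kappa_i$ which is constant at the unit over $C_i$.

The fiberwise commutator of length $(b+1)v+1$ is a composite of $b+1$ copies of $\kappa$.
It is therefore fiberwise pointed homotopic to
\[
\kappa_0\circ(1\wedge\kappa_1)\circ\cdots\circ(1\wedge\kappa_b).
\]
This composite is constant at the unit over every $C_i$, and hence over $B$.
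Passing to sections, we obtain $\nil\mathcal{G}(P)_{(p)}\le(b+1)v$.
\end{proof}

\end{document}
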